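\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),font=\normalfont}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\A{\mathbb A}
\def\P{\mathbb P}
\def\Gm{\mathbb G_{\mathrm m}}
\def\1{\mathbf 1}
\def\O{\mathcal O}
\def\D{\mathcal D}
\def\MS{\mathrm{MS}}
\def\Sm{\mathrm{Sm}}
\def\Sp{\mathrm{Sp}}
\def\Nis{\mathrm{Nis}}
\def\st{\mathrm{st}}
\def\id{\mathrm{id}}
\def\KMW{\mathrm K^{\mathrm{MW}}}
\def\HQ{\mathrm H\Q}
\def\Hdg{\mathrm H\Omega}
\def\dlog{d\log}
\DeclareMathOperator{\map}{map}
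\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\title{The motivic homology of open varieties without $\mathbb A^1$-invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the maps into a smooth scheme in the category $\MS$ of non-$\A^1$-invariant motivic spectra: its homology, with arbitrary coefficients, is the $\P^1$-stabilization of its compactly supported Nisnevich cohomology.
Over a field of characteristic zero, this expresses the mapping spectra between smooth varieties in terms of the Morel--Voevodsky sphere.
In particular, the zeroth stable homotopy group of a smooth variety is a colimit of Milnor--Witt idele class groups, and it is generated by iterated residues of points.
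These classes are transcendental in general, and they act on functions by averaging over small tori.
For the affine line, we show that $(a_m)$ is the sequence of moments of a map $\1\to\A^1_+$ iff $\sum a_mt^m/m$ is the diagonal of the logarithm of a rational function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\MS_S$ be the category of motivic spectra of Annala, Hoyois, and Iwasa \cite{AI,AHI,atiyah}, and let $T=\Sigma^{-1}\P^1$.
In \cite{Hoyois}, Hoyois studies the splitting
\[
\Gm=T\oplus\A^1\oplus\A^1
\]
and shows that $T$ behaves as it does in $\A^1$-homotopy theory: the Milnor--Witt relations hold, and $\1_\Q^+=\HQ$.
Burghardt \cite{Burghardt} and Park \cite{Park} have since proved that the sphere $\1$ is $\A^1$-invariant over a field of characteristic zero.
Over such a field, maps into a smooth projective variety are thus the same in $\MS$ as in the Morel--Voevodsky category.
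The difference between the two theories lies in the maps into \emph{open} varieties, beginning with the summand $\A^1$ above. The purpose of this article is to compute these maps.

For an \'etale morphism $e\colon X\to P$ and a Nisnevich sheaf of spectra $F$ on $\Sm_X$, let $e_!F$ be the Nisnevich sheaf on $\Sm_P$ associated with
\[
V\mapsto\bigoplus_{\Hom_P(V,X)}F(V).
\]
If $e$ is an open immersion, this is the extension by zero. We write $\tilde\Gamma(V\times(\P^1)^n,F)$ for the direct summand $(\Omega^n_{\P^1}F)(V)$ of $\Gamma(V\times(\P^1)^n,F)$.

\begin{theorem}[The homology of open varieties, {Section~\ref{sec:zero}}]\label{thm:A}
Let $S$ be a noetherian scheme of finite dimension, $P$ a smooth projective $S$-scheme, and $e\colon X\to P$ an \'etale morphism. For every $E\in\MS_S$ and $Y\in\Sm_S$, there is a natural isomorphism
\[
\map(Y_+,X_+\otimes E)\simeq\colim_n\tilde\Gamma\bigl(Y\times P\times(\P^1)^n,\,e_!\Sigma^n_{\P^1}\Sigma^{\Omega_X}E\bigr).
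\]
\end{theorem}

Every smooth scheme is locally of this form; see also Remark~\ref{rmk:compactification}.
The right-hand side involves only the $E$-cohomology of smooth schemes and ordinary sheaf theory. For $E=\1$ over a field of characteristic zero, it is therefore an expression in classical motivic stable cohomotopy.

In degree zero, we obtain an extension of Morel's theorem from the point to all smooth varieties. If $F$ is a field and $v$ is a closed point of $\P^1_F$, let $F_v$ be the henselization of $F(x)$ at $v$. Performing this operation $N$ times, starting with $k$, yields a field $L$ and, for every $M\in\MS_k$, an \emph{iterated residue} $\rho\colon\pi_0\Gamma(L,M\otimes T^N)\to[\1,M]$ (Construction~\ref{cst:residue}).

\begin{theorem}[The zeroth stable homotopy group, {Section~\ref{sec:pi0}}]\label{thm:B}
Let $X$ be a smooth scheme over a field $k$ of characteristic zero and let $q\in\Z$.
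\begin{enumerate}
\item If $e\colon X\to P$ is \'etale and $P$ is smooth and projective of pure dimension $d$, then
\[
[\1,X_+\otimes T^q]\simeq\colim_nH^{d+n}_\Nis\bigl(P\times(\P^1)^n,\,e_!\KMW_{d+n+q}(\omega_X)\bigr).
\]
\item The group $[\1,X_+\otimes T^q]$ is generated by the iterated residues $\rho(\gamma s)$, where $N\geq 0$, $\gamma\in X(L)$, and $s\in\KMW_{N+q}(L)$.
\end{enumerate}
\end{theorem}

In $\A^1$-homotopy theory, the corresponding group is generated by transfers from closed points. This is far from true in $\MS$.
Call a map $\phi\colon\1\to X_+$ a \emph{stable point} of $X$. Since Hodge cohomology is representable, $\phi$ induces a linear form $\phi^*\colon\O(X)\to k$, and we determine exactly which linear forms occur.
Let $A_N\subset k[[z_1,\dotsc,z_N]]$ be the ring of algebraic power series, let $A_N^\circ=A_N[1/z_1\cdots z_N]$, and let $\CT\colon A_N^\circ\to k$ be the constant term. A \emph{toric germ} in $X$ is a $k$-morphism $\gamma\colon\Spec A_N^\circ\to X$ with $N\geq 0$. Over $\mathbb C$, the number $\CT(\gamma^*f)$ is the average of $f\circ\gamma$ over a small compact torus.

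\begin{theorem}[Stable points and toric germs, {Section~\ref{sec:toric}}]\label{thm:C}
Let $X$ be a smooth scheme over an algebraically closed field $k$ of characteristic zero. The image of $[\1,X_+]\to\Hom_k(\O(X),k)$ is the subgroup generated by the forms $f\mapsto\CT(\gamma^*f)$, where $\gamma$ is a toric germ in $X$.
\end{theorem}

The \emph{moments} of a stable point $\phi$ of $\A^1=\Spec k[x]$ are the numbers $\phi^*(x^m)$. The \emph{diagonal} of a power series $\sum c_az^a$ in $N$ variables is $\Diag(\sum c_az^a)=\sum_mc_{m,\dotsc,m}t^m$.

\begin{theorem}[The affine line, {Section~\ref{sec:line}}]\label{thm:D}
Let $k$ be a field of characteristic zero. The following conditions are equivalent for a sequence $(a_m)_{m\geq 1}$ in $k$:
\begin{enumerate}
\item The $a_m$ are the moments of a map $\1\to\A^1_+$ in $\MS_k$.
\item There are $N\geq 0$ and $\alpha\in A_N^\circ$ with $a_m=\CT(\alpha^m)$ for all $m\geq 1$.
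\item There is a rational power series $R(z_1,\dotsc,z_N)$ with $R(0)=1$ and $\sum_{m\geq 1}a_mt^m/m=\Diag\log R$.
\end{enumerate}
Moreover, if $\Hdg$ is the Hodge cohomology spectrum, then $(a_m)_{m\geq 0}$ is the sequence of moments of a map $\1\to\A^1_+\otimes\Hdg$ if and only if $\sum a_mt^m$ is the diagonal of a rational power series.
\end{theorem}

For example, there is a stable point with moments $\binom{2m}{m}^2$, whose generating series is an elliptic integral, whereas the moments of a zero-cycle have a rational generating series. No single term of the colimit in Theorem~\ref{thm:B} suffices (Remark~\ref{rmk:no-stage}).
Theorem~\ref{thm:B} describes the group of stable points itself, while Theorems \ref{thm:C} and~\ref{thm:D} describe its action on functions. We do not know whether a map $\1\to(\A^1,0)$ is determined by its moments.

The closest earlier results are the following. Burghardt proves that $(\A^1,0)$ is rational in characteristic zero \cite{Burghardt}. Zhang's six operations \cite{Zhang} identify the homology of $X$ with a cohomology with compact support, which is defined by means of the left adjoint $e_\sharp$ of $e^*\colon\MS_P\to\MS_X$; our main technical result is a formula for that adjoint. By \cite[Theorem 1.1]{Park}, our results apply equally to logarithmic motivic spectra. For proper $X$, Theorem~\ref{thm:B}(i) reduces to a computation of Asok and Haesemeyer \cite{AH}. The top cohomology of $e_!\mathrm K^{\mathrm M}_d$ and its generation by flags come from the class field theory of Kato and Saito \cite{KS}, and R\"ulling and Saito use them to define higher local symbols on reciprocity sheaves \cite{RS}. For localizing motives, Efimov \cite{Efimov} computes the K-homology of open varieties using the formal neighborhood of the boundary. Theorem~\ref{thm:A} uses the henselian neighborhood instead, for which proper base change fails (see \cite{Devadas}), and the point is that $\P^1$-stabilization repairs this failure.

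\subsection*{Conventions}

Schemes are noetherian of finite Krull dimension, and smooth morphisms are of finite type. We set $\MS_S=\Sp_{\P^1}(\mathcal P_{\Nis,\mathrm{sbu}}(\Sm_S,\Sp))$, where sbu is smooth blowup excision and $\P^1$ is pointed at $\infty$. We write $M\{n\}=\Sigma_{\P^1}^nM$ and $\Gamma(V,M)=\map(V_+,M)$, and we also denote by $M$ the Nisnevich sheaf $\Gamma(-,M)$. Sheaves are evaluated on henselizations and fields by passing to the colimit, and all cohomology is Nisnevich cohomology.

Besides smooth base change, the smooth projection formula, and Zariski descent for $\MS$, we use the following facts:
\begin{itemize}
\item $p_\sharp\simeq p_*\Sigma^{\Omega_p}$ if $p$ is smooth and projective \cite[Theorem 1.1(i)]{atiyah}.
\item The maps $0,\infty\colon\1\to\P^1_+$ are homotopic \cite[Theorem 4.1]{AHI}.
\item For a unit $a$, the class $[a]\colon\1\to T$ and the automorphism $\langle a\rangle$ of $\P^1$ satisfy $[ab]=[a]+[b]+\eta[a][b]$ and $\langle a^2\rangle=1$ \cite[Theorem 3.4 and Proposition 5.2]{Hoyois}.
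\end{itemize}

\section{Stable proper base change}\label{sec:base-change}

Fix a morphism of schemes $X\to B$, and set $\D(V)=\MS_{V\times_BX}$ for $V\in\Sm_B$. Let $\D$ be the total category of this coefficient system: its objects are the pairs $(V,M)$ with $M\in\D(V)$, and a morphism $(V,M)\to(V',M')$ consists of $f\colon V'\to V$ and a map $M\to f_*M'$.

\begin{definition}
Let $\Phi\colon\D\to\Sp$ be a functor. For $f\colon V'\to V$ and $M\in\D(V')$, the tautological morphism $(V,f_*M)\to(V',M)$ induces a map
\[
\beta_f\colon\Phi(V,f_*M)\to\Phi(V',M).
\]
We say that $f$ is \emph{$\Phi$-proper} if $\beta_f$ is an isomorphism for all $M$. We call $\Phi$ a \emph{cohomology functor} if:
\begin{enumerate}
\item $\Phi(V,-)$ is exact for every $V$;
\item $U\mapsto\Phi(U,M_U)$ is a Zariski sheaf on $V$ for every $(V,M)$;
\item closed immersions in $\Sm_B$ are $\Phi$-proper.
\end{enumerate}
\end{definition}

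The maps $\beta_f$ are compatible with composition. By (ii), a morphism is $\Phi$-proper if it is so over all sufficiently small open subschemes of its target.

\begin{construction}[Stabilization]
Let $p\colon\P^1_V\to V$ be the projection. For $N\in\D(V)$, set
\[
p^!N=p^*N\{1\}\quad\text{and}\quad\kappa N=\fib(p^!N\to\infty_*N\{1\}).
\]
Then $p_*\kappa N=\Omega_{\P^1}\Sigma_{\P^1}N=N$, and the unit map $N\{1\}\to p_*p^*N\{1\}$ gives a natural splitting
\begin{equation}\label{eqn:split}
p_*p^!N=N\oplus N\{1\}.
\end{equation}
By smooth base change, $\kappa$ commutes with direct images and with restriction to open subschemes. We obtain an endofunctor $K(V,N)=(\P^1_V,\kappa N)$ of $\D$, and the tautological morphisms $(V,p_*\kappa N)\to(\P^1_V,\kappa N)$ form a natural transformation $\sigma\colon\id\to K$. If $\Phi$ is a cohomology functor, then so are $\Phi K$ and
\[
\Phi^\st=\colim(\Phi\to\Phi K\to\Phi K^2\to\dotsb),
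\]
where the transition maps at $x\in\D$ are the maps $\Phi(\sigma_{K^nx})$.
\end{construction}

\begin{theorem}[Stable proper base change]\label{thm:base-change}
For any cohomology functor $\Phi$, every projective morphism in $\Sm_B$ is $\Phi^\st$-proper.
\end{theorem}

We first treat the projective line, by comparing the two projections from $\P^1\times\P^1$ on objects supported on the diagonal. The general case follows by fibering in curves, as in the proof of proper base change in \'etale cohomology.

\begin{lemma}\label{lem:gysin}
Let $p\colon\P^1_V\to V$ be the projection.
\begin{enumerate}
\item There is an isomorphism $p_\sharp\simeq p_*(-)\{1\}$, so that $p_*$ is left adjoint to $p^!$.
\item Let $s$ be a section of $p$, and let $g_s\colon s_*N\to p^!N$ be adjoint to the identity of $N$. Write $p_*g_s=(u_s,v_s)$ with respect to \eqref{eqn:split}. Then $u_s\colon N\to N$ is an isomorphism.
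\end{enumerate}
\end{lemma}

\begin{proof}
(i) The sheaf $\Omega_p$ is trivialized by $dx$ and $x^{-2}dx$ on the two standard charts. Hence $\Sigma^{\Omega_p}\1$ is glued from two copies of $\1\{1\}$ along $\langle x^{\pm2}\rangle=1$, and it is isomorphic to $\1\{1\}$. The claim follows from the isomorphism $p_\sharp\simeq p_*\Sigma^{\Omega_p}$.

(ii) The map $v_s$ is $p_*g_s$ followed by restriction to $\infty$, and the latter is homotopic to restriction to $0$. Thus, for each $a\in\{0,\infty\}$, $v_s$ is the direct image of some map $s_*N\to a_*N\{1\}$. Over the open subscheme of $V$ where $s$ avoids $a$, we have $a^*s_*N=0$, so this map is null. These two open subschemes cover $V$, so $v_s$ is locally null.

If $(\epsilon,\epsilon')\colon N\oplus N\{1\}\to N$ is the counit, then $\epsilon u_s+\epsilon'v_s=\id$. Therefore $\epsilon u_s$ is locally an isomorphism, hence an isomorphism. Since $u_s$ is natural in $N$, it commutes with the endomorphism $\epsilon$ of $N$, so it is invertible on both sides.
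\end{proof}

\begin{lemma}\label{lem:key}
Let $P=\P^1_V$ and let $\phi\colon M\to N$ be a map in $\D(P)$ such that $p_*\phi$ is null. Then the composite
\[
\Phi(P,M)\xrightarrow{\phi}\Phi(P,N)\xrightarrow{\sigma}\Phi K(P,N)
\]
is null.
\end{lemma}

\begin{proof}
Let $q_1,q_2\colon P\times_VP\to P$ be the projections and let $\delta$ be the diagonal, which is a section of the projective line $q_1$. The two maps
\[
\beta_{q_1},\beta_{q_2}\colon\Phi(P,N)=\Phi(P,q_{i*}\delta_*N)\to\Phi(P\times_VP,\delta_*N)
\]
are homotopic, since both are inverse to the isomorphism $\beta_\delta$. We compute in two ways the composite
\[
c\colon\Phi(P,M)\xrightarrow{\phi}\Phi(P,N)\xrightarrow{\beta_{q_i}}\Phi(P\times_VP,\delta_*N)\xrightarrow{g_\delta}\Phi(P\times_VP,q_1^!N).
\]

Take $i=2$. By naturality of $\beta_{q_2}$ and of $g_\delta$, the map $c$ factors through $\Phi(P,q_{2*}q_1^!\phi)$. Smooth base change gives $q_{2*}q_1^!\phi\simeq p^!p_*\phi\simeq0$, so $c$ is null.

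Take $i=1$. The map $\beta_{q_1}$ is an isomorphism on $\infty_*N\{1\}$, being inverse to $\beta_\infty$. The splitting \eqref{eqn:split} therefore induces a splitting
\[
\Phi(P\times_VP,q_1^!N)=\Phi K(P,N)\oplus\Phi(P,N\{1\}),
\]
in which $\beta_{q_1}$ on $q_1^!N$ is $\sigma\oplus\id$. The first component of $c$ is thus
$\sigma\circ\Phi(u_\delta)\circ\Phi(\phi)\simeq\Phi K(u_\delta)\circ\sigma\circ\Phi(\phi)$.
As $u_\delta$ is invertible by Lemma~\ref{lem:gysin}, this proves the claim.
\end{proof}

\begin{proposition}\label{prop:P1}
The projection $p\colon P=\P^1_V\to V$ is $\Phi^\st$-proper.
\end{proposition}

\begin{proof}
Call a map $\phi$ in $\D(P)$ a \emph{ghost} if $p_*\phi$ is null. In that case, the direct image of $\kappa^n\phi$ along $P\times(\P^1)^n\to V\times(\P^1)^n$ is $\kappa^np_*\phi\simeq 0$. Applying Lemma~\ref{lem:key} to each $\kappa^n\phi$, we see that $\phi$ induces zero on $\pi_*\Phi^\st(P,-)$. It also induces zero on $\pi_*\Phi^\st(V,p_*(-))$. Consider the exact functor
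\[
C(M)=\cofib\bigl(\beta_p\colon\Phi^\st(V,p_*M)\to\Phi^\st(P,M)\bigr).
\]
By the long exact sequence, a composite of two ghosts induces zero on $\pi_*C$. In particular, $C(M)=0$ if $p_*M=0$.

For any section $s$ we have $C(s_*N)=0$, since $\beta_s\beta_p=\id$. The map $g_0\colon 0_*N\to p^!N$ lifts to $\kappa N$, because $\infty^*0_*N=0$, and the direct image of the lift is the isomorphism $u_0$. Hence $C(\kappa N)\simeq C(0_*N)=0$. The fiber sequence defining $\kappa$ now shows that $C(p^*N)=0$ for all $N$.

For arbitrary $M$, let $M'$ be the cofiber of the counit $p^*p_*M\to M$. The map $M\to M'$ is a ghost by the triangle identity, and it induces an isomorphism on $C$. Repeating this once, we obtain a map $M\to M''$ which is both zero and bijective on $\pi_*C$. Thus $C(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base-change}]
Since the question is local on the target and closed immersions are $\Phi^\st$-proper, it suffices to treat $p\colon\P^n_V\to V$. We use induction on $n$, the case $n=1$ being Proposition~\ref{prop:P1}. For $n\geq2$ and $1\leq i\leq n$, let $b_i\colon W_i\to\P^n_V$ be the blowup of $\Lambda_i=\{x_0=x_i=0\}$. The scheme $W_i$ is closed in $\P^n_V\times\P^1$, and it is a Zariski-locally trivial $\P^{n-1}$-bundle over $\P^1_V$. Both $b_i$ and $pb_i$ are therefore $\Phi^\st$-proper, so that $\beta_p$ is an isomorphism on the essential image of $b_{i*}$.

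Given $M\in\D(\P^n_V)$, set $M_0=M$ and $M_i=\fib(M_{i-1}\to b_{i*}b_i^*M_{i-1})$. Then $M_i$ vanishes outside $\Lambda_1\cap\dotsb\cap\Lambda_i$, so $M_n=0$. By exactness, $\beta_p$ is an isomorphism on $M$.
\end{proof}

\section{Extension by zero}\label{sec:zero}

We now suppose that $e\colon X\to B$ is \'etale. For $V\in\Sm_B$, we also write $e_!$ for the left adjoint of restriction from the small Nisnevich site of $V$ to that of $V\times_BX$. It is given by the same formula as in the introduction, so the two uses of the notation are compatible. Its stalk at a henselian local scheme $W$ essentially \'etale over $V$ is
\begin{equation}\label{eqn:stalk}
(e_!F)(W)=\bigoplus_{\Hom_B(W,X)}F(W).
\end{equation}
In particular, $e_!$ commutes with the formation of homotopy sheaves. Since $e_!$ commutes with inverse images of sheaves, there are exchange transformations $e_!f_*\to f_*e_!$, and we obtain a functor
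\[
\Phi\colon\D\to\Sp,\qquad\Phi(V,M)=\Gamma(V,e_!M).
\]

\begin{lemma}\label{lem:Phi}
The functor $\Phi$ is a cohomology functor.
\end{lemma}

\begin{proof}
Exactness and descent are clear. Let $i\colon Z\to V$ be a closed immersion and let $W$ be as in \eqref{eqn:stalk}. Then $W\times_VZ$ is either empty or henselian local with the same residue field as $W$. In the latter case, $\Hom_B(W,X)=\Hom_B(W\times_VZ,X)$ because $e$ is \'etale. Thus $e_!i_*\to i_*e_!$ is an isomorphism on stalks. This suffices, as $V$ is noetherian of finite dimension.
\end{proof}

\begin{theorem}[The formula for $e_\sharp$]\label{thm:sharp}
Let $e\colon X\to B$ be \'etale. For all $M\in\MS_X$ and $V\in\Sm_B$, the canonical maps of sheaves $e_!(M\{n\})\to(e_\sharp M)\{n\}$ induce an isomorphism
\[
\colim_n\tilde\Gamma\bigl(V\times(\P^1)^n,e_!(M\{n\})\bigr)\xrightarrow{\sim}\Gamma(V,e_\sharp M).
\]
\end{theorem}

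\begin{proof}
Let $\mathcal L$ be the symmetric monoidal category of lax symmetric $\P^1$-spectra in $\mathcal P_\Nis(\Sm_B,\Sp)$ \cite[\S1.3]{AI}. Let $\tau\in\mathcal L$ be the free object on $\P^1$ in level one, with its canonical map $\tau\to\1$, and let $\Theta=\Hom(\tau,-)$, so that $(\Theta F)_r=\Omega_{\P^1}F_{r+1}$. Then $\MS_B$ is the reflective subcategory of those $F\in\mathcal L$ such that $F\to\Theta F$ is an isomorphism and each $F_r$ satisfies smooth blowup excision. Define
\[
QF=\colim_n\Hom(\tau^{\otimes n},F),
\]
and let $\iota\colon\id\to Q$ be the canonical map, which is an isomorphism on $\MS_B$.

As $e$ is \'etale, we have $\Sm_X=(\Sm_B)_{/X}$, and $e_!$ is left adjoint to the restriction of Nisnevich sheaves from $\Sm_B$ to $\Sm_X$. It satisfies the projection formula, so applying it levelwise gives the left adjoint of restriction on lax spectra. We thus have a lax spectrum $F$ with $F_r=e_!(M\{r\})$, whose reflection in $\MS_B$ is a map $\lambda\colon F\to e_\sharp M$. We must show that $Q\lambda$ is an isomorphism.

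\emph{The lax spectrum $QF$ belongs to $\MS_B$.}
We have $F_r(V)=\Phi(V,M_V\{r\})$. Since the section $\infty$ is $\Phi$-proper, $\Phi K(V,N)$ is the fiber of the restriction $\Phi(\P^1_V,p^*N\{1\})\to\Phi(V,N\{1\})$, and $\Phi(\sigma)$ is induced by the map
\[
e_!N\simeq e_!\Omega_{\P^1}(N\{1\})\to\Omega_{\P^1}e_!(N\{1\}).
\]
For $N=M_V\{r\}$, this is the adjoint structure map of $F$. Iterating, we find $(\Theta^nF)_r(V)=\Phi K^n(V,M_V\{r\})$, naturally in $V$, where the map $\tau\to\1$ in any one factor corresponds to $\sigma$ in that factor. Filtered colimits of Nisnevich sheaves of spectra are computed objectwise, so
\[
(QF)_r(V)=\Phi^\st(V,M_V\{r\}).
\]
Under this identification, the map $QF\to\Theta QF$ is $\Phi^\st(\sigma)$. This is an instance of $\beta_p$, hence an isomorphism by Theorem~\ref{thm:base-change}.

Let $b\colon V'\to V$ be the blowup of a closed immersion $i\colon Z\to V$ in $\Sm_B$, with exceptional divisor $h\colon Z'\to V$. Since $M$ satisfies smooth blowup excision on $\Sm_X$ in all weights, evaluation on smooth $V\times_BX$-schemes shows that
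\[
M_V\simeq b_*M_{V'}\times_{h_*M_{Z'}}i_*M_Z
\]
in $\D(V)$, and similarly for $M\{r\}$. Applying the exact functor $\Phi^\st(V,-)$ and using Theorem~\ref{thm:base-change} for $b$, $i$, and $h$, we conclude that $(QF)_r$ satisfies smooth blowup excision.

\emph{The map $Q\lambda$ is an isomorphism.}
By the previous step, $\iota_F=\mu\circ\lambda$ for some $\mu\colon e_\sharp M\to QF$. The universal property of $\lambda$ shows that $Q\lambda\circ\mu$ is the isomorphism $\iota_{e_\sharp M}$. On the other hand, $Q\mu\circ Q\lambda=Q(\iota_F)$. This map differs from the isomorphism $\iota_{QF}$ by the automorphism of
\[
QQF=\colim_{m,n}\Hom(\tau^{\otimes m}\otimes\tau^{\otimes n},F)
\]
that exchanges the two tensor factors. Hence $Q\lambda$ has a right inverse and a left inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $p\colon P\to S$ is the structure map, then
\[
X_+\otimes E=p_\sharp e_\sharp E_X\simeq p_*\Sigma^{\Omega_P}e_\sharp E_X\simeq p_*e_\sharp\Sigma^{\Omega_X}E_X.
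\]
Apply Theorem~\ref{thm:sharp} with $B=P$, $M=\Sigma^{\Omega_X}E_X$, and $V=Y\times P$.
\end{proof}

\begin{remark}\label{rmk:compactification}
The scheme $B$ in Theorem~\ref{thm:sharp} may be singular. By \cite[Theorem 1.1]{Zhang}, the isomorphism $X_+\otimes E\simeq p_*e_\sharp\Sigma^{\Omega_X}E_X$ holds for any open immersion $e$ of a smooth $S$-scheme into a proper one. Theorem~\ref{thm:A} is therefore also valid for an arbitrary compactification of a smooth separated $S$-scheme. We will not use this.
\end{remark}

\section{The zeroth stable homotopy group}\label{sec:pi0}

Let $k$ be a field. We say that $E\in\MS_k$ is \emph{connective} if the Nisnevich sheaves $E\otimes T^m$, $m\in\Z$, have no negative homotopy sheaves.

\begin{proposition}\label{prop:pi0}
Let $E$ be connective and let $e\colon X\to P$ be \'etale, with $P$ smooth and projective of pure dimension $d$. Then the spectrum $\map(\1,X_+\otimes E)$ is connective, and
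\[
[\1,X_+\otimes E]\simeq\colim_nH^{d+n}\bigl(P\times(\P^1)^n,\,e_!\pi_{d+n}(\Sigma^{\Omega_X}E\{n\})\bigr).
\]
\end{proposition}

\begin{proof}
The sheaf $e_!(\Sigma^{\Omega_X}E\{n\})$ is $(d+n)$-connective, and Nisnevich cohomological dimension is bounded by Krull dimension. Its sections on $P\times(\P^1)^n$ thus form a connective spectrum whose $\pi_0$ is the displayed group. The complement of the summand $\tilde\Gamma$ comes from schemes of smaller dimension, so it does not contribute to $\pi_0$. We conclude by Theorem~\ref{thm:A}.
\end{proof}

\begin{construction}[Iterated residues]\label{cst:residue}
Let $F$ be a field, $G$ a Nisnevich sheaf of spectra on $(\P^1_F)^N$, $q\colon(\P^1_F)^N\to\P^1_F$ a projection, and $v\in\P^1_F$ a closed point. Recall that $F_v$ is the fraction field of the henselian local ring at $v$. By excision, there is a boundary map
\[
\partial_{q,v}\colon\Gamma((\P^1_{F_v})^{N-1},G)\to\Sigma\Gamma_v(\P^1_F,q_*G)\to\Sigma\Gamma((\P^1_F)^N,G).
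\]
A \emph{flag} $\xi$ of length $N$ over $k$ is an ordering of the $N$ coordinates together with a tower of fields $k=F_0\subset\dotsb\subset F_N=L$ with $F_i=(F_{i-1})_{v_i}$. Composing $N$ boundary maps gives
\[
\partial_\xi\colon\pi_0\Gamma(L,G)\to\pi_{-N}\Gamma((\P^1_k)^N,G).
\]
For $M\in\MS_k$, let $\tr\colon\Gamma((\P^1_k)^N,M\{N\})\to\Gamma(k,M)$ be the projection onto the summand $\tilde\Gamma$. We define
\[
\rho_\xi=\tr\circ\,\partial_\xi\colon\pi_0\Gamma(L,M\otimes T^N)\to[\1,M].
\]
This map is natural in $M$. A point $\gamma\in X(L)$ and a class $s\in\pi_0\Gamma(L,E\otimes T^N)$ have a product $\gamma s\in\pi_0\Gamma(L,X_+\otimes E\otimes T^N)$, so they define an element $\rho_\xi(\gamma s)\in[\1,X_+\otimes E]$.
\end{construction}

The next lemma is a variant of the generation of top cohomology by Parshin chains \cite[\S1.6]{KS}.

\begin{lemma}\label{lem:flags}
If $G$ is a connective sheaf on $(\P^1_k)^N$, the images of the maps $\partial_\xi$ generate $\pi_{-N}\Gamma((\P^1_k)^N,G)$.
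\end{lemma}

\begin{proof}
Let $\Pi=(\P^1_k)^N$. Replacing $G$ by $\pi_0G$, we may assume that $G$ is a sheaf of abelian groups. By induction on $N$, over all fields, it suffices to show for $N\geq1$ that the images of the maps $\partial_{q,v}$ generate $H^N(\Pi,G)$.

Local cohomology at a point of codimension $c$ vanishes in degrees $>c$. By the coniveau spectral sequence, $H^r$ of a scheme of dimension $r$ is therefore generated by classes supported at points of codimension $r$. It is thus enough to consider a class supported at a closed point $y\in\Pi$. It is the boundary of a class in $H^{N-1}(\Pi^h_y-y,G)$, which we may in turn assume to be supported at a point of codimension $N-1$. That point lies over the generic point of an integral closed curve $C\subset\Pi$ through $y$, so our class comes from $H^{N-1}_{C^h_y-y}(\Pi^h_y-y,G)$.

Choose a projection $q$ that is finite on $C$, let $v=q(y)$, and let $\Pi'$ be the base change of $q$ to the henselian local ring at $v$. Then $C^h_y$ is a connected component of $C\times_\Pi\Pi'$. It is thus closed in $\Pi'$, and $C^h_y-y$ lies in the generic fiber $(\P^1_{k_v})^{N-1}$. Excision identifies the above group with $H^{N-1}_{C^h_y-y}((\P^1_{k_v})^{N-1},G)$, compatibly with boundary maps. Hence our class is in the image of $\partial_{q,v}$.
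\end{proof}

\begin{theorem}[Generation by residues]\label{thm:generators}
Let $E\in\MS_k$ be connective and let $X\in\Sm_k$. Then $[\1,X_+\otimes E]$ is generated by the elements $\rho_\xi(\gamma s)$.
\end{theorem}

\begin{proof}
Choose a finite open cover of $X$ by schemes $X_i$ that are \'etale over powers of $\P^1$. By Proposition~\ref{prop:pi0}, $\map(\1,U_+\otimes E)$ is connective for every intersection $U$ of these. Hence $\bigoplus_i[\1,X_{i+}\otimes E]\to[\1,X_+\otimes E]$ is surjective, and we may assume that there is an \'etale map $e\colon X\to P=(\P^1)^d$.

Let $p\colon P\to\Spec k$ be the structure map and let $M=X_+\otimes E=p_\sharp e_\sharp E_X$. The unit $e_\sharp E_X\to p^*M$ induces the first map in
\begin{equation}\label{eqn:unit-trace}
\pi_0\Gamma(P,e_\sharp E_X\{d\})\to\pi_0\Gamma(P,M\{d\})\xrightarrow{\tr}[\1,M].
\end{equation}
Proposition~\ref{prop:pi0} for $E\otimes T^i$ gives $[\1,M\{i\}]=0$ for $i>0$. Consequently, $\tr$ and the projection $[\1,P_+\otimes M]\to[\1,M]$ are bijective. Under the isomorphism $p_*(-)\{d\}\simeq p_\sharp$ obtained by iterating Lemma~\ref{lem:gysin}(i), the first map of \eqref{eqn:unit-trace} is a section of this projection, by the triangle identity. Thus \eqref{eqn:unit-trace} is bijective.

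By Theorem~\ref{thm:sharp}, every element of $[\1,M]$ is therefore in the image of
\[
\pi_{-N}\Gamma((\P^1)^N,e_!(E\otimes T^N))\to\pi_{-N}\Gamma((\P^1)^N,M\otimes T^N)\xrightarrow{\tr}[\1,M]
\]
for some $N=d+n$. By Lemma~\ref{lem:flags} and \eqref{eqn:stalk}, the source is generated by the images under $\partial_\xi$ of the groups
\[
\pi_0\Gamma(L,e_!(E\otimes T^N))=\bigoplus_{\gamma\in\Hom_P(\Spec L,X)}\pi_0\Gamma(L,E\otimes T^N).
\]
The unit is induced by the graph $X\to X\times P$, so it sends an element $s$ of the summand indexed by $\gamma$ to $\gamma s$. We conclude by naturality of $\partial_\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In characteristic zero, $\1\in\MS_k$ is $\A^1$-invariant by \cite[Theorem 3.1.1]{Burghardt} or \cite[Corollary 1.2]{Park}, so it is the Morel--Voevodsky sphere. By Morel's theorems \cite{MorelConn,Morel}, it is connective and $\pi_0(T^m)=\KMW_m$ as a sheaf. More generally, $\pi_r(\Sigma^{\mathcal E}T^m)=\KMW_{m+r}(\det\mathcal E)$ if $\mathcal E$ is locally free of rank $r$. The two assertions are now Proposition~\ref{prop:pi0} and Theorem~\ref{thm:generators} for $E=T^q$.
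\end{proof}

\begin{remark}
The same proof works over any perfect field over which $\1$ is $\A^1$-invariant. By \cite[Corollary 1.2]{Park}, this includes the perfect fields admitting resolution of singularities.
\end{remark}

\section{Toric germs}\label{sec:toric}

From now on $k$ has characteristic zero. Let $\Hdg\in\MS_k$ be the ring spectrum representing Hodge cohomology relative to $k$, with bonding maps given by $c_1(\O(1))$. The sheaf $\Hdg\otimes T^m$ is $\Omega^m$ in degree zero, so $\Hdg$ is connective. For $\phi\colon\1\to X_+\otimes\Hdg$ and $f\in\O(X)=[X_+,\Hdg]$, we define $\phi^*(f)\in[\1,\Hdg]=k$ by applying $f$ and multiplying. If $E$ is $\1$ or $\Hdg$, the naturality of $\rho_\xi$ gives
\begin{equation}\label{eqn:action}
\rho_\xi(\gamma s)^*(f)=\rho_\xi(\gamma^*(f)\,\bar s),
\end{equation}
where $\bar s\in\Omega^N_{L/k}$ is the image of $s$. We now make the right-hand side explicit. Write $\dlog z=\dlog z_1\wedge\dotsb\wedge\dlog z_N$, and set $\Res(g\,\dlog z)=\CT(g)$ for $g\in A_N^\circ$.

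\begin{lemma}\label{lem:symbols}
The unit $\1\to\Hdg$ sends $\eta$ to $0$ and $[a]$ to $\pm\dlog a$.
\end{lemma}

\begin{proof}
The image of $\eta$ lies in $H^1(\P^1,\O)=0$. Hence $[ab]=[a]+[b]$ in Hodge cohomology, so the image of the universal class $[x]$ in $\Omega^1(\Gm)$ is an invariant form $c\,\dlog x$. By definition, $[x]$ is a retraction of the Mayer--Vietoris map $T\to\Gm$ \cite[\S\S2--3]{Hoyois}. The boundary of $c\,\dlog x$ in $H^1(\P^1,\Omega^1)$ is thus $\pm c_1(\O(1))$, whence $c=\pm1$.
\end{proof}

We call a flag \emph{standard} if all $v_i$ are the origin. Its field $L_N\subset k((z_1))\dotsb((z_N))$ is the henselization of $k(z_1,\dotsc,z_N)$ for the lexicographic monomial valuation, and it contains $A_N^\circ$.

\begin{lemma}\label{lem:residue}
Let $\xi$ be a flag of length $N$ with field $L$, and consider $\rho_\xi\colon\Omega^N_{L/k}\to k$.
\begin{enumerate}
\item If $\xi$ is standard, then $\rho_\xi=\pm\Res$ on the forms over $A_N^\circ$.
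\item If $k$ is algebraically closed, then $L$ is a filtered union of $k$-subalgebras isomorphic to $A_N^\circ$, over each of which $\rho_\xi=\pm\Res$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a projection $q\colon(\P^1_F)^N\to\P^1_F$, the trace identifies $Rq_*\Omega^N$ with $\Omega^1[1-N]$. On $\P^1_F$, the boundary map at $v$ followed by the trace is, up to sign, the classical residue $\Omega^1_{F_v/F}\to F$. Hence $\rho_\xi$ is, up to sign, the composite of the classical residues
\[
\Omega^i_{F_i/k}=\Omega^{i-1}_{F_{i-1}/k}\otimes_{F_{i-1}}\Omega^1_{F_i/F_{i-1}}\to\Omega^{i-1}_{F_{i-1}/k}.
\]
For a standard flag, this composite extracts the coefficient of $\dlog z$, which proves (i).

For (ii), we first show by induction that $F_i\simeq L_i$ compatibly with the composite residues to $k$. Let $F'$ be the residue field of $v_i$, a finite extension of $F_{i-1}\simeq L_{i-1}$, say of degree $r$. The field $L_{i-1}$ is henselian with algebraically closed residue field of characteristic zero. Therefore $F'$ is generated by the monomials $z^a$ with $a$ in a lattice containing $\Z^{i-1}$ with index $r$. A triangular basis $z'$ of this lattice with positive diagonal identifies $F'$ with $L_{i-1}$. We have $\dlog z=r\,\dlog z'$ and $\CT(\operatorname{Tr}g)=r\CT(g)$, so the trace on top forms preserves the residue. Finally, $F_i$ is the henselization of $F'(z_i)$ at $z_i=0$, where $z_i=x-x(v_i)$, and the residue at $v_i$ is the residue at $z_i=0$ followed by the trace. This completes the induction.

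We may thus assume that $L=L_N$. The lexicographic valuation ring of $k(z)$ is the filtered union of the local rings $k[w]_{(w)}$, where $w=(w_1,\dotsc,w_N)$ runs over the bases of the group of monomials whose members have positive valuation. Henselizing and inverting the monomials exhibits $L_N$ as the filtered union of the corresponding copies of $A_N^\circ$. A monomial change of basis preserves $\CT$, and $\dlog w=\pm\dlog z$.
\end{proof}

\begin{lemma}\label{lem:jacobi}
Let $g_1,\dotsc,g_N$ be units of $A_N^\circ$. The linear form
\[
A_N^\circ\to k,\qquad f\mapsto\Res(f\,\dlog g_1\wedge\dotsb\wedge\dlog g_N),
\]
is a $\Z$-linear combination of forms $\CT\circ\,\theta^{-1}$, where $\theta$ is a $k$-automorphism of $A_N^\circ$. If $g_i\in z_iA_N^\times$ for all $i$, it is a single such form.
\end{lemma}

\begin{proof}
Suppose first that $g_i\in z_iA_N^\times$. Since $A_N$ is the henselization of $k[z]_{(z)}$, the substitution $z_i\mapsto g_i$ is an automorphism $\theta$ of $A_N$ and of $A_N^\circ$. It preserves $\Res$; this is Jacobi's residue formula. Indeed, over $k[[z]][1/z_1\cdots z_N]$ the kernel of $\Res$ consists of the exact forms, and $\theta(\dlog z)-\dlog z$ is exact. The form in question is therefore $\CT\circ\,\theta^{-1}$.

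In general, each $g_i$ is a monomial times a unit of $A_N$. As the wedge product is multilinear and alternating, we may assume that each $g_i$ is either $z_i$ or in $A_N^\times$. Writing $\dlog g_i=\dlog(z_ig_i)-\dlog z_i$ in the second case reduces us to the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A toric germ $\gamma$ defines a point of $X(L_N)$. If $\xi$ is standard, then by \eqref{eqn:action} and Lemmas \ref{lem:symbols} and~\ref{lem:residue}(i),
\begin{equation}\label{eqn:germ}
\rho_\xi(\gamma[z_1]\dotsm[z_N])^*(f)=\pm\CT(\gamma^*f).
\end{equation}
This holds over any field of characteristic zero.

Conversely, by Theorem~\ref{thm:B}(ii), it suffices to consider a stable point $\rho_\xi(\gamma s)$ with $s=\eta^j[g_1]\dotsm[g_{N+j}]$. By \eqref{eqn:action} and Lemma~\ref{lem:symbols}, it acts by zero if $j>0$. If $j=0$, Lemma~\ref{lem:residue}(ii) provides a subalgebra $A_N^\circ\subset L$ over which $\gamma$ is defined and in which the $g_i$ are units. The stable point then acts by $f\mapsto\pm\Res(\gamma^*(f)\,\dlog g_1\wedge\dotsb\wedge\dlog g_N)$, and we conclude by Lemma~\ref{lem:jacobi}.
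\end{proof}

\section{The affine line}\label{sec:line}

Let $\mathcal R_k\subset tk[[t]]$ be the set of series $\Diag\log R$, where $R\in k[z_1,\dotsc,z_N]_{(z)}$ for some $N\geq1$ and $R(0)=1$. For $v\in\Z_{>0}^N$, set $\Diag_v(\sum c_az^a)=\sum_mc_{mv}t^m$. The following lemma is a multiplicative analogue of the passage from algebraic to rational series due to Furstenberg \cite{Furstenberg} and Denef--Lipshitz \cite{DL}, and its proof adapts their idea.

\begin{lemma}\label{lem:log-diagonals}
\leavevmode
\begin{enumerate}
\item $\mathcal R_k$ is a $\Q$-vector space, and $\mathcal R_{\bar k}\cap k[[t]]=\mathcal R_k$.
\item If $u\in A_N$, $u(0)=1$, and $v\in\Z_{>0}^N$, then $\Diag_v\log u\in\mathcal R_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The substitution $z_N\mapsto z_Nz_{N+1}$ adds a variable without changing the diagonal, so $\mathcal R_k$ is a group. To divide $\Diag\log R$ by $r\geq2$, we may replace $R$ by $R/R|_{z_1=0}$ and assume that $R\equiv1$ modulo $z_1$. Let $u=R^{1/r}$. With a new variable $w$, we have
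\[
\frac{(1+w)^r-R}{rw}=\Bigl(1-\frac{u-1}{w}\Bigr)\cdot\frac1r\sum_{i=0}^{r-1}(1+w)^{r-1-i}u^i.
\]
After the substitution $z_1=ww'$, both factors are power series in $w,w',z_2,\dotsc,z_N$ with constant term $1$, and the left-hand side is rational. Only the monomials of degree zero in $w$ before the substitution contribute to the diagonal, and the logarithm of the first factor has none. Hence
\[
\Diag\log\frac{1+u+\dotsb+u^{r-1}}{r}\in\mathcal R_k.
\]
The same holds with $R^{-1}$ and $u^{-1}$ in place of $R$ and $u$. Subtracting gives $\Diag\log u^{r-1}\in\mathcal R_k$. As $u=R/u^{r-1}$, we get $\Diag\log u\in\mathcal R_k$, as desired.

If $R$ is defined over a finite Galois extension $k'/k$ and $\ell=\Diag\log R$ has coefficients in $k$, then $[k':k]\,\ell=\Diag\log\mathrm{N}_{k'/k}(R)$. This proves the second assertion.

(ii) Suppose first that $u$ is rational. The product of the series $u(\zeta_1z_1,\dotsc,\zeta_Nz_N)$ over all $\zeta_i\in\mu_{v_i}(\bar k)$ has the form $R(z_1^{v_1},\dotsc,z_N^{v_N})$ with $R$ rational over $k$. Then $\Diag\log R=v_1\dotsm v_N\Diag_v\log u$, and we conclude by (i).

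In general, let $O=k[z]_{(z)}$. By the local structure of \'etale algebras, $u$ lies in $B_{\mathfrak m}\subset A_N$, where $B$ is a finite free $O$-algebra, say of rank $r$, which is \'etale at a maximal ideal $\mathfrak m$ with residue field $k$. We can write $u$ as a quotient of two elements of $B$ that are congruent to $1$ modulo $\mathfrak m$ and that lie in all other maximal ideals. So we may assume that $u$ is itself such an element. Let $\chi(w)\in O[w]$ be its characteristic polynomial. Since $B\otimes_OA_N=A_N\times B'$ with $u$ nilpotent in $B'/(z)$, we have $\chi(w)=(w-u)\psi(w)$, where $\psi\in A_N[w]$ is monic and congruent to $w^{r-1}$ modulo $(z)$. Thus
\[
-w^{1-r}\chi(w)=u\cdot(1-w/u)\cdot w^{1-r}\psi(w).
\]
The logarithm of the second factor involves only positive powers of $w$, and that of the third only negative powers. After the substitution $z_i\mapsto w^rz_i$, all three factors are power series with constant term $1$, and the left-hand side becomes a rational power series $R(z,w)$. Therefore
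\[
\Diag_v\log u=\Diag_{(v,\,r(v_1+\dotsb+v_N))}\log R,
\]
which lies in $\mathcal R_k$ by the rational case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Write $\mathbf z=z_1\dotsm z_N$. The implication (ii)~$\Rightarrow$~(i) is \eqref{eqn:germ} for the germ with $\gamma^*x=\alpha$.

(iii)~$\Rightarrow$~(ii). For $m\geq1$, $a_m$ is the coefficient of $\mathbf z^m$ in $z_1\partial_{z_1}\log R$, so that
\[
a_m=\Res\bigl(\mathbf z^{-m}\,\dlog(z_1R)\wedge\dlog z_2\wedge\dotsb\wedge\dlog z_N\bigr).
\]
By Lemma~\ref{lem:jacobi}, this is $\CT(\alpha^m)$ with $\alpha=\theta^{-1}(\mathbf z^{-1})$.

(i)~$\Rightarrow$~(iii). Moments are preserved by extension of the base field, so by Lemma~\ref{lem:log-diagonals}(i) we may assume $k$ algebraically closed. By Theorem~\ref{thm:C}, we may further assume that $a_m=\CT(\alpha^m)$. Choose $b\geq1$ with $\mathbf z^b\alpha\in A_N$. Then
\[
\sum_{m\geq1}\CT(\alpha^m)\frac{t^m}{m}=-\Diag_{(1,b,\dotsc,b)}\log(1-z_0\mathbf z^b\alpha),
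\]
which lies in $\mathcal R_k$ by Lemma~\ref{lem:log-diagonals}(ii).

It remains to treat maps $\1\to\A^1_+\otimes\Hdg$. If $R$ is a rational power series, take $\xi$ standard, $\gamma^*x=\mathbf z^{-1}$, and $s=R\,\dlog z$. By \eqref{eqn:action} and Lemma~\ref{lem:residue}(i), the moments of $\rho_\xi(\gamma s)$ are the coefficients of $\pm\Diag R$.

For the converse, diagonals of rational series form a vector space, so by Galois averaging we may assume $k$ algebraically closed. By Theorem~\ref{thm:generators} and Lemma~\ref{lem:residue}(ii), it suffices to consider the sequences $a_m=\CT(g\alpha^m)$ with $g,\alpha\in A_N^\circ$. Choose $b\geq 1$ such that $\mathbf z^bg$ and $\mathbf z^b\alpha$ lie in $A_N$, and let $c_{i_0,\dotsc,i_N}$ be the coefficients of the algebraic series $\mathbf z^bg/(1-z_0\mathbf z^b\alpha)$. Then $\sum a_mt^m$ is the diagonal of
\[
\sum c_{i_0,\,b(i_1+1),\dotsc,\,b(i_N+1)}\,z_0^{i_0}\dotsm z_N^{i_N}.
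\]
This series is again algebraic: it is obtained by averaging over roots of unity, replacing $z_i^b$ by $z_i$, subtracting restrictions to coordinate hyperplanes, and dividing by $\mathbf z$. By \cite[Theorem 6.2]{DL}, the diagonal of an algebraic power series in $N+1$ variables is the diagonal of a rational power series in $2N+2$ variables.
\end{proof}

\begin{remark}[The colimit is not attained]\label{rmk:no-stage}
Let $k=\bar\Q$ and $X=\A^1\subset\P^1$. By the proof of Theorem~\ref{thm:generators}, the bijection \eqref{eqn:unit-trace} takes the image of the $n$th term of the colimit in Theorem~\ref{thm:B}(i) to sums of residues along flags of length $n+1$. By the above proof, their moment series are diagonals of rational series in $2n+4$ variables. On the other hand, $\binom{2m}{m}^r=\CT(\alpha^m)$ for $\alpha=\prod_{i=1}^r(z_i+2+z_i^{-1})$, and Harder and Kramer-Miller show that $\sum_m\binom{2m}{m}^rt^m$ is not the diagonal of a rational series in $r$ or fewer variables \cite[Theorem 3.3]{HK}. Hence no term of the colimit surjects onto $[\1,\A^1_+]$.
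\end{remark}

\begin{remark}
Theorem~\ref{thm:D} does not depend on the $\A^1$-invariance of the sphere. By \cite[Corollary 6.3 and Theorem 7.4]{Hoyois}, the unit of $\Hdg$ factors through $\HQ$, which is connective and satisfies $\pi_0\Gamma(L,\HQ\otimes T^N)=\mathrm K^{\mathrm M}_N(L)_\Q$. Using Theorem~\ref{thm:generators} with $E=\HQ$ in place of Theorem~\ref{thm:B}(ii) gives Theorem~\ref{thm:C} with rational coefficients, and this suffices by Lemma~\ref{lem:log-diagonals}(i).
\end{remark}

\end{document}
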